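# ON THE EXISTENCE OF STABLE BUNDLES WITH GIVEN CHERN CLASSES IN ANY DIMENSION

Claude

*Autonomous unpublished manuscript*

RÉSUMÉ : Sur une variété projective lisse de dimension $n$, on réalise par des fibrés stables toutes les classes de Grothendieck de rang $r\ge n$ situées dans certaines régions ouvertes de grand discriminant. En rang $r\ge 2n-2$, on peut fixer toutes les classes de Chern sauf $c_2$.

ABSTRACT: On a smooth projective variety of dimension $n$, in any characteristic, we realize by stable bundles all Grothendieck classes of rank $r\ge n$ lying in certain open regions of large discriminant. The bound $r\ge n$ is optimal. In rank $2\le r<n$ we obtain stable reflexive sheaves, locally free outside codimension $r+1$. In rank $r\ge 2n-2$, all Chern classes other than $c_2$ can be fixed arbitrarily.

## I. Introduction

On a polarized surface, stable bundles of given rank $r\ge2$ and given $c_1$ exist for every large $c_2$. This is the theorem of Hirschowitz and Laszlo [H&L] and of Li and Qin [L&Q]. Our aim is to prove a theorem of this kind on a smooth projective variety $X$ of any dimension $n\ge 2$, with control of all the Chern classes.

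The determination of the Chern classes of stable bundles is Problem 1 of Nakashima's survey [N]. On Calabi–Yau threefolds it is the subject of the conjectures of Douglas, Reinbacher and Yau [DRY]. The general result quoted in both is Maruyama's [M2]: for $r\ge n$ there are stable bundles with any $c_1$ and with $c_2$ of arbitrarily large degree. It prescribes neither $c_2$ nor the higher classes. The precise answers that we know of concern special varieties, above all $\mathbf P^3$ ([Ha], [MR]).

Let $H$ be a hyperplane section of $X$, let $\Lambda$ be the intersection of two general such sections, and let $\xi$ be *any* class of rank $r$ in the Grothendieck group of $X$. For $r\ge n$ we prove the following (Theorem V.5, Corollaries V.7 and V.8).

**(a)** For all large $m$, the class $\xi+m[\mathcal O_H]$ is that of a stable bundle. More generally, $\mathrm{ch}_2,\dots,\mathrm{ch}_n$ can be prescribed, subject only to integrality, once a large multiple of $H$ is added to $c_1$.

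**(b)** For all large $s$, and then all large $m$, the class $\xi-m[\mathcal O_\Lambda(-s)]$ is that of a stable bundle. The same holds far out in an open cone around this ray, the rank and determinant being fixed. For $n=2$ this is the existence theorem of [H&L].

**(c)** With rank and determinant fixed and $c_2$ of order $m$, the classes $c_j$ can be varied independently over ranges of order $m^{j-1}$.

These statements are false for bundles of rank $r<n$. For $2\le r<n$ they remain true for reflexive sheaves, with singularities of the largest possible codimension. For $r\ge 2n-2$ we prove more (Theorem V.6).

**(d)** One can take $s=0$ in (b). One can also fix $c_1,c_3,\dots,c_n$ arbitrarily and add a large multiple of $H^2$ to $c_2$. On $\mathbf P^n_{\mathbf C}$, every topological bundle of rank $r$ with given $c_1$, large $c_2$, and $|c_j|\le\varepsilon c_2^{\,j-1}$ for $j\ge3$ has a stable algebraic structure.

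The method of [H&L] smooths a singular sheaf, which requires the vanishing of an obstruction group. We cannot arrange this in higher dimension. We use instead Maruyama's elementary transformations, in the form with Cohen–Macaulay sheaves on divisors studied by Abe [A]. Rank $n$ suffices when the sheaf on the divisor needs $j$ generators only in codimension at least $j$. The main point is to produce such sheaves on a fixed divisor, with classes filling an open cone. We obtain them as direct images from $X\times\mathbf P^1$, a device suggested by Schwarzenberger's bundles [S] and Fløystad's monads [F]. The other ingredient is an existence theorem for globally generated bundles (Proposition II.6).

We do not know whether (d) holds for $n\le r<2n-2$. Unlike [H&L], we assert nothing about the smoothness of the moduli spaces.

## II. Notation and preliminary lemmas

The variety $X$ is smooth, projective and connected, of dimension $n\ge2$, over an algebraically closed field. We fix a very ample line bundle $\mathcal O(1)$, of class $H$. Degree, slope $\mu$ and stability (in Mumford's sense) refer to a fixed ample class, which need not be $H$. Sheaves are coherent, and $F|_p$ is the fibre of $F$ at a point $p$.

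All our general position arguments are the following dimension count. Let $W$ be a vector space and let $Z\subset Y\times W$ be constructible, with fibres over $Y$ of codimension at least $c$ in $W$. Then the fibre of $Z$ over a general $w\in W$ has codimension at least $c$ in $Y$. For instance, a general map from $\mathcal O^a$ to a globally generated bundle of rank $b$ has rank at most $i$ only in codimension at least $(a-i)(b-i)$.

In the Grothendieck ring $K(X)$ we put
$$t=[\mathcal O(-1)],\qquad x=1-t=[\mathcal O_H],\qquad \eta^\dagger=-\eta^\vee .$$
Thus $x^{n+1}=0$, the class $t$ is a unit of $\mathbf Z[x]$, and $t^sx^2=[\mathcal O_\Lambda(-s)]$. The additive involution $\dagger$ preserves determinants, and $(t^{-k}\eta)^\dagger=t^k\eta^\dagger$.

DEFINITION 1. — *A* lattice *is a finitely generated group $\Gamma\subset K(X)$ of classes of rank $0$ such that $x\in\Gamma$ and $x\Gamma\subset\Gamma$. We write $\Gamma'$ for its subgroup of classes with trivial determinant, and we fix a norm on $\Gamma\otimes\mathbf R$.*

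Every finite set of classes of rank $0$ lies in a lattice. We have $x\Gamma\subset\Gamma'$, and $t$ acts as an automorphism on $\Gamma$ and $\Gamma'$.

LEMMA 2. — *Let $\beta_1,\dots,\beta_N$ generate an abelian group $G$, and let $v=\sum\lambda_i\beta_i\in G\otimes\mathbf R$ with all $\lambda_i>0$. There is $\varepsilon>0$ such that, for all large real $\nu$, every $\gamma\in G$ with $\|\gamma-\nu v\|\le\varepsilon\nu$ is a sum $\sum l_i\beta_i$ with integers $l_i\ge\varepsilon\nu$.*

*Proof.* Every $\gamma'\in G$ is an integral combination of the $\beta_i$ with coefficients $O(\|\gamma'\|+1)$. Apply this to $\gamma'=\gamma-\sum\lfloor\nu\lambda_i\rfloor\beta_i$. □

LEMMA 3. — *Let $k\ge1$, and let $P=\sum_{i=0}^n e_ix^i$ with integers $e_i=O(k^{i+1})$. Then $P=\sum_{a=0}^n t^{ak}P_a$, where the $P_a\in\mathbf Z[x]$ have coefficients $O(k)$.*

*Proof.* Put $y=1-t^k$. For $0\le a\le i$ we have
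$$y^ax^{i-a}=k^ax^i+\sum_{l>i}O(k^l)\,x^l .$$
Write the lowest nonzero coefficient of $P$ as $e_i=\sum_{a=0}^i d_ak^a$ with $d_a=O(k)$. Subtracting $\sum d_ay^ax^{i-a}$ removes it and preserves the hypothesis. After at most $n+1$ such steps, expand the powers of $y$. □

*Notation:* Let $\Sigma$ be the additive monoid of classes $[V]-\operatorname{rk}V$, where $V$ is a globally generated bundle on $X$.

LEMMA 4. —
*(i) $\Sigma$ is stable under $\dagger$. It contains $t^{-a}-1$ and $1-t^a$ for $a\ge0$, and in particular $x$.*

*(ii) If $\beta,\beta'\in\Sigma$, then $\beta\beta'+n(\beta+\beta')\in\Sigma$.*

*(iii) If $\gamma$ has rank $0$, then $t^{-a}\gamma\in\Sigma+x\mathbf Z[x]$ for all large $a$.*

*Proof.* (i) The dual of the kernel of a surjection $\mathcal O^N\to V$ is globally generated. This operation is standard; see [ACM].

(ii) By dividing by general sections or adding trivial summands, we can represent $\beta$ and $\beta'$ by bundles of rank exactly $n$. Take their tensor product.

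(iii) Every bundle is a quotient of some $\mathcal O(-b)^N$. Hence $\gamma=[V]-Nt^b$ for some bundle $V$ of rank $N$, and $V(a)$ is globally generated for large $a$. □

LEMMA 5. — *There is a constant $C$ such that $mx+\sum_{j=1}^n a_jx^j\in\Sigma$ for all integers $k\ge1$, $m\ge Ck$ and $|a_j|\le k^j$.*

*Proof.* By pulling back along a finite linear projection, we may assume that $X=\mathbf P^n$. The Chern character embeds $G=x\mathbf Z[x]$ in $G_{\mathbf R}=\bigoplus_{j\ge1}\mathbf RH^j$. By Lemma 4(i), $\Sigma$ generates $G$.

We first show that $H$ is interior to the convex cone spanned by $\Sigma$. Apply Lemma 4(ii) to $N\beta$ and $Nx$, divide by $N^2$, and let $N\to\infty$. This shows that the closure of the cone is stable under multiplication by $x$.

Let $\lambda\ne0$ be a linear form which is nonnegative on $\Sigma$, and let $j$ be the largest integer with $\lambda(x^j)\neq0$. Then $\lambda(x^j)>0$. If $j\ge2$, we get
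$$0\le\lambda\bigl(x^{j-2}(1-t^a)\bigr)=a\,\lambda(x^{j-1})-\binom a2\lambda(x^j)$$
for all $a\ge 0$, which is impossible. So $j=1$ and $\lambda(H)=\lambda(x)>0$, as required.

It follows that $H$ is a combination, with positive coefficients, of finitely many elements of $\Sigma$ which generate $G$. Thus Lemma 2 applies with $v=H$.

Let $q$ denote pull-back by the endomorphism of $\mathbf P^n$ which squares the coordinates. It preserves $\Sigma$, and $q(H^j)=2^jH^j$. Choose a bounded set $P\ni0$ with $G_{\mathbf R}=G+P$, and a bounded set $Q$ containing $q(P)$ and the cube $\sum[-1,1]H^j$. By Lemma 2, there is an integer $M\ge1$ such that
$$G\cap(\nu H+Q-P)\subset\Sigma\qquad\text{for }\nu\ge M .$$
We claim that, for all $e\ge0$,
$$G\cap(\nu H+q^eQ)\subset\Sigma\qquad\text{for }\nu\ge(2^{e+1}-1)M. \tag{1}$$
This is clear for $e=0$. Let $e>0$ and $u\in Q$. Write $MH+u=\sigma+p$ with $\sigma\in G$ and $p\in P$. Then $\sigma\in\Sigma$, and
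$$\nu H+q^eu=q^e\sigma+\bigl((\nu-2^eM)H+q^{e-1}(qp)\bigr).$$
This proves (1) by induction.

Finally, let $C_1\ge 1$ be a constant, choose $e$ with $C_1k\le2^e<2C_1k$, and put $m=2^{e+1}Mk_0+k$ with $k_0=1$. The class in the statement is $(m+a_1)H+\sum_{j\ge2}b_jH^j$, where
$$|b_j|\le C_2(m+k^j)\le C_2(4C_1M+2)k^j$$
and $C_2$ depends only on $n$. If $C_1$ is large enough, then $|b_j|\le (C_1k)^j\le2^{ej}$ for $j\ge2$, so (1) applies. Larger values of $m$ are obtained by adding $x\in\Sigma$. □

PROPOSITION 6. — *Let $\Gamma$ be a lattice. There is $\varepsilon>0$ such that, for all large $m$,*
$$mx+\sum_{j=0}^{n-1}x^j\eta_j\in\Sigma\qquad\text{whenever }\eta_j\in\Gamma,\ \ \|\eta_j\|\le\varepsilon m^{j+1}.$$

*Proof.* Call a family of classes depending on an integer $k\ge1$ *cheap* if adding $Ckx$ brings it into $\Sigma$, for some constant $C$. A sum of boundedly many cheap families is cheap. By Lemma 5, polynomials of the form $\sum_{j\ge1}O(k^j)x^j$ are cheap. It suffices to show that $\sum x^j\eta_j$ is cheap when $\|\eta_j\|\le k^{j+1}$, for we can then take $k=\lfloor m/C\rfloor$.

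By Lemma 4(iii), $\Gamma$ has a finite generating set, stable under change of sign, each element $\gamma$ of which satisfies
$$v=\gamma+p\in\Sigma,\qquad v'=-\gamma+p'\in\Sigma$$
for some $p,p'\in x\mathbf Z[x]$. It is enough to show that $bx^j\gamma$ is cheap for such a $\gamma$ and for $0\le b\le k^{j+1}$. For $j=0$, write $b\gamma=bv-bp$.

For $j\ge1$, the integer $b$ is a sum of two products $ac$ with $0\le a\le k$ and $0\le c\le k^j$. For a suitable constant $C$, the classes $\beta=Ckx+cx^j$ and $\beta'=Ckx$ lie in $\Sigma$. Apply Lemma 4(ii) to $(av,\beta)$ and to $(av',\beta')$, and add. We find that $\Sigma$ contains
$$ac\,x^j\gamma+\bigl(ap\beta+ap'\beta'+na(p+p')+n(\beta+\beta')\bigr).$$
The bracket has the form $\sum_{i\ge1}O(k^i)x^i$, so its negative is cheap. Hence $ac\,x^j\gamma$ is cheap. □

## III. The construction

DEFINITIONS 1. — *(i) A sheaf $S$ is* $e$-thin *if it is a globally generated torsion sheaf of homological dimension at most $1$ and if, for every $j\ge1$,*
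$$\operatorname{codim}\{p\in X:\dim S|_p\ge j\}\ge j-e .$$
*We say* thin *for $0$-thin.*

*(ii) Let $S$ be $e$-thin. Choose a presentation $0\to R\to\mathcal O^N\to S\to0$, so that $R$ is locally free, and let $\varphi:\mathcal O^N\to R^\vee$ be the transpose of the inclusion. Let $F$ be a sheaf such that $F(s)$ is globally generated. A* modification *of $F$ along $S$, with twist $s$, is the cokernel $E$ of a map*
$$(\varphi,\psi):\ \mathcal O(-s)^N\longrightarrow R^\vee(-s)\oplus F .$$
*It is* generic *if $\psi$ is general.*

Since $\varphi$ is injective, we have
$$0\to F\to E\to(\operatorname{coker}\varphi)(-s)\to0,\qquad [E]=[F]+t^s[S]^\dagger. \tag{2}$$

*Examples:* The structure sheaf of a divisor is thin. Next, let $B$ be a globally generated bundle of rank $b$ and let $\varphi:\mathcal O^b\to B$ be general. Then $S=\operatorname{coker}\varphi^\vee$ is thin, because $\varphi$ has corank at least $j$ only in codimension at least $j^2$. Here $[S]^\dagger=[B]-b$, an arbitrary element of $\Sigma$.

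In the second example, a large class requires a support of large degree. We now construct large classes on a fixed support.

Let $V$ be a globally generated bundle on $X$, with $\beta=[V]-\operatorname{rk}V$. Put $\mathcal V=V^\vee\boxtimes\mathcal O(-n)$ on $X\times\mathbf P^1$. We consider two kinds of data, which we call *pencils*.

*First kind.* Here $\operatorname{rk}V=a+1\ge2$, and the datum is a map $u:\mathcal V\to\mathcal O^a$. Its maximal minors define a complex $\det\mathcal V\to\mathcal V\to\mathcal O^a$. We put
$$\mathcal G=\operatorname{coker}u,\qquad\kappa=[\det V]-1-\beta .$$

*Second kind.* Here $\operatorname{rk}V=a$, and the data are maps $u:\mathcal V\to\mathcal O^a$ and $f:\mathcal O(-1)\boxtimes\mathcal O(-n)\to\mathcal O$. We form the tensor product of these two complexes, and put
$$\mathcal G=\operatorname{coker}u\otimes\operatorname{coker}f,\qquad\kappa=t^{-1}x\beta .$$

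In both cases we have a complex of bundles of length $2$ with cokernel $\mathcal G$, exact outside the support of $\mathcal G$. Its restriction to $X\times\{\mathrm{pt}\}$ has class $\kappa^\vee$. Let $\pi:X\times\mathbf P^1\to X$ be the projection, and put $\mathcal G(l)=\mathcal G\otimes\mathcal O_{\mathbf P^1}(l)$.

LEMMA 2. — *Let $\mathcal G_1,\dots,\mathcal G_N$ come from pencils whose data are general. For all $l_i\ge n$, the sheaf $\bigoplus\pi_*\mathcal G_i(l_i)$ is thin, and*
$$[\pi_*\mathcal G_i(l_i)]^\dagger=[\pi_*\mathcal G_i]^\dagger-l_i\kappa_i .$$

*Proof.* Consider first one pencil and one point $p\in X$. Let $\ell(p)\le\infty$ be the length of the restriction of $\mathcal G$ to $\{p\}\times\mathbf P^1$. We claim that, for $1\le j\le n+1$, the condition $\ell(p)\ge j$ has codimension at least $j$ in the space of data.

By global generation, the data restrict on $\{p\}\times\mathbf P^1$ to arbitrary matrices of binary forms of degree $n$. If $\ell(p)\ge j$, then $\mathcal O_{\mathbf P^1}^a$ has a quotient $M$ of length exactly $j$ which factors through $\mathcal G$. The quotients of length $j$ supported at exactly $i$ points depend on $i+(a-1)j$ parameters.

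Fix such a quotient $M$. Since $n\ge j-1$, the map $H^0(\mathcal O(n))^a\to H^0(M(n))$ is onto. So the vanishing of $u$ in $M$ imposes $j\operatorname{rk}V$ linear conditions.

- For the first kind, the codimension is at least $(a+1)j-i-(a-1)j=2j-i\ge j$.
- For the second kind, $f$ must also vanish at the $i$ points. The codimension is at least $aj+i-i-(a-1)j=j$.

This proves the claim. The data of the different pencils are independent. Hence, for general data and $j\le n+1$, the locus where $\sum\ell_i(p)\ge j$ has codimension at least $j$ in $X$. In particular $\sum\ell_i(p)\le n$ everywhere.

The support of $\mathcal G_i$ is therefore finite over a proper closed subset of $X$, and has codimension at least $2$ in $X\times\mathbf P^1$. By the acyclicity lemma [P&S], our complex is a resolution of $\mathcal G_i$. So $\mathcal G_i$ is zero or Cohen–Macaulay of dimension $n-1$. The same holds for $\pi_*\mathcal G_i(l_i)$, which thus has homological dimension at most $1$.

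Finite direct images commute with base change. So the fibre of $\pi_*\mathcal G_i(l_i)$ at $p$ has dimension $\ell_i(p)\le n$, and it is spanned by $H^0(\mathcal O_{\mathbf P^1}(l_i))^a$. This proves thinness. The class formula follows from the resolution and from $\chi(\mathcal O_{\mathbf P^1}(l))=l+1$. □

PROPOSITION 3. — *Let $\Gamma$ be a lattice. There are $\varepsilon>0$ and $\tau\in\Gamma$, with $\det\tau=\mathcal O(\delta)$ for some $\delta\ge0$, such that the following holds. For all large $m$ and all $\eta_1,\dots,\eta_N\in\Gamma'$ of norm at most $\varepsilon m$, there are sheaves $S_1,\dots,S_N$ with thin direct sum such that*
$$[S_a]^\dagger=\tau-mx^2-\eta_a .$$

*Proof.* Choose a finite set of generators $\gamma$ of $\Gamma'$, stable under change of sign. By Proposition II.6, for some integer $c>0$, the monoid $\Sigma$ contains all the classes $\gamma+cx$ and $cx\pm x^j$ with $2\le j\le n-1$.

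Take pencils of the first kind for the classes $\beta=\gamma+cx$. Here $\det V=\mathcal O(c)$, so
$$\kappa\in-\gamma+x^2\mathbf Z[x].$$
Take pencils of the second kind for $\beta=x$ and $\beta=cx\pm x^j$. These give
$$\kappa=t^{-1}x^2\qquad\text{and}\qquad\kappa=t^{-1}(cx^2\pm x^{j+1}).$$

The classes of the second kind generate $x^2\mathbf Z[x]$, and $t^{-1}x^2$ is interior to the cone which they span in $x^2\mathbf R[x]$. The sum of the classes of the first kind lies in $x^2\mathbf R[x]$. Consequently all these classes $\kappa_i$ together generate $\Gamma'$, and $t^{-1}x^2=\sum\lambda_i\kappa_i$ with all $\lambda_i>0$. By Lemma II.2, we can write
$$t^{-1}(mx^2+\eta_a)=\sum_i l_{ai}\kappa_i\qquad\text{with integers } l_{ai}\ge n .$$

Take $N$ general copies $\mathcal G_{ai}$ of each pencil, and put
$$S_a=\bigoplus_i\pi_*\mathcal G_{ai}(l_{ai})\otimes\mathcal O_X(1),\qquad\tau=t\sum_i[\pi_*\mathcal G_{ai}]^\dagger .$$
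The resolutions show that $\tau$ depends only on the bundles $V$, and that it lies in $x\mathbf Z[x]+\Gamma'$. Hence $\det\tau=\mathcal O(\delta)$. We have $\delta\ge0$ because this is the determinant of a torsion sheaf. Lemma 2 gives the rest. □

In higher rank we shall also use bundles on a hyperplane section.

LEMMA 4. — *Let $S$ be thin and let $\beta\in\Sigma$. There is a sheaf $S'$ such that $S\oplus S'$ is $(n-2)$-thin and $[S']^\dagger=x(n-1-\beta)$.*

*Proof.* Let $Y$ be a general hyperplane section. Restrict to $Y$ a globally generated bundle representing $\beta^\dagger$. By dividing by general sections or adding trivial summands, we get a globally generated bundle $B$ of rank $n-1$ on $Y$. Its class on $X$ is $x(n-1+\beta^\dagger)$, so $S'=B(1)$ has the required class.

On $Y$, the fibre of $S\oplus S'$ has dimension at least $j$ exactly where $\dim S|_p\ge j-n+1$. As $Y$ is general, this locus has codimension at least $j-n+2$ in $X$. □

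## IV. Local freeness of the generic modification

DEFINITION 1. — *A sheaf of rank $r\ge2$ is* admissible *if it has homological dimension at most $1$ and is locally free outside a closed subset of codimension at least $r+1$.*

An admissible sheaf has depth at least $2$ at every point where it is not free, so it is reflexive. If $r\ge n$, it is a vector bundle.

PROPOSITION 2. — *Let $F$ be admissible of rank $r$, and let $E$ be a generic modification of $F$ along $S$.*

*(i) If $S$ is thin, then $E$ is admissible.*

*(ii) If $S$ is $e$-thin and $r\ge n+e$, with $e\ge0$, then $E$ is locally free.*

*Proof.* By (2), $E$ has homological dimension at most $1$. Let $U$ be the open set where $F$ is locally free. The kernel of $\varphi|_p$ is $(S|_p)^\vee$. So $E$ is free at $p\in U$ as soon as $\psi|_p$ is injective on this kernel.

Let $U_j\subset U$ be the locus where $\dim S|_p=j$, with $j\ge1$. Since $F(s)$ is globally generated, the restriction of $\psi|_p$ to the kernel is an arbitrary linear map from a space of dimension $j$ to one of dimension $r$. For general $\psi$, injectivity therefore fails on a subset of $U_j$ of codimension at least $r-j+1$. In $X$, this subset has codimension at least
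$$(j-e)+(r-j+1)=r+1-e .$$
Both assertions follow. □

## V. The generic modification is stable

We call a class in $K(X)$ *realizable* if it is the class of a stable admissible sheaf. We say that a torsion-free sheaf $F$ has *gap* $c$ if $\mu(G)<\mu(F)-c$ for every subsheaf $G$ with $0<\operatorname{rk}G<\operatorname{rk}F$.

LEMMA 1. — *In either case of Proposition IV.2, suppose that $F$ has gap $\deg S$. Then $E$ is stable, and so $[F]+t^s[S]^\dagger$ is realizable.*

*Proof.* The sheaf $E/F$ is torsion, of degree $\deg S\ge0$. For $G\subset E$ of intermediate rank,
$$\mu(G)\le\mu(G\cap F)+\deg S<\mu(F)\le\mu(E).\qquad\square$$

The next lemma is essentially Maruyama's existence argument [M2].

LEMMA 2. — *Let $L$ be a line bundle, $r\ge2$ and $c\ge0$. There is an admissible sheaf $F$ of rank $r$, determinant $L$ and gap $c$, such that $[F]-r$ lies in every lattice containing $[L]-1$.*

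*Proof.* Put $F_0=\mathcal O^{r-1}\oplus L$. Choose $a>0$ with $\mu_{\max}(F_0)<\mu(F_0)+a\deg H-c$. Let $D\in|raH|$ be a smooth irreducible divisor, with equation $f$. For large $k$, let $F_1$ be the generic modification of $F_0$ along $\mathcal O_D$ with twist $k$, defined by $\psi\in H^0(F_0(k))$. It is admissible, of slope $\mu(F_0)+a\deg H$. We show that it has gap $c$; then $F=F_1(-a)$ has all the required properties.

Suppose that $G_1\subset F_1$ is saturated, of intermediate rank, with $\mu(G_1)\ge\mu(F_1)-c$. By the choice of $a$, it is not contained in $F_0$. The subsheaf $G=G_1\cap F_0$ is saturated in $F_0$, and its slope is bounded below independently of $k$. By Grothendieck's lemma ([G]; [Hu&Le], Lemma 1.7.9), such subsheaves of $F_0$ form a bounded family. They therefore depend on at most $d$ parameters, with $d$ independent of $k$.

At the generic point of $D$ we have $F_1=F_0+\mathcal O\cdot\psi/f$, and $G_1$ maps onto $F_1/F_0$. So $G$ contains an element congruent to $\psi$ modulo $f$. Hence the image of $\psi$ in $(F_0/G)(k)$ vanishes at every point of $D$ where $F_0/G$ is free. These points are dense in $D$.

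For large $k$, the sections of $F_0(k)$ take arbitrary values at any $d+1$ distinct points. Each $G$ then imposes at least $d+1$ conditions on $\psi$. So for general $\psi$ there is no such $G_1$. □

Lemma 1 only applies to modifications of bounded degree. For unbounded degree we argue by specialization.

PROPOSITION 3. — *Let $F$ be stable and admissible of rank $r$, with $F(s)$ globally generated. Then $[F]+rt^s\beta$ is realizable for every $\beta\in\Sigma$.*

*Proof.* Write $\beta=[B]-b$ with $B$ globally generated of rank $b$. The cokernels of the injective maps
$$\mathcal O(-s)^{rb}\longrightarrow B(-s)^r\oplus F$$
form a flat family over an irreducible base. They have the required class and homological dimension at most $1$. Where $F$ is locally free, the general map drops rank only in codimension at least $r+1$. So the general cokernel is admissible. Being torsion-free and stable is an open condition [M1], and it suffices to find one stable member.

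Let $\varphi:\mathcal O^b\to B$ be general, and let $D$ be the divisor of $f=\det\varphi$. Let $E$ be the cokernel of $(\varphi^{\oplus r},\psi)$, with $\psi$ general. Off $D$ we have $E=F$.

At a generic point of $D$, the map $\varphi$ has corank one, so it is equivalent to $\operatorname{diag}(f,1,\dots,1)$. There, $E$ is the cokernel of a map
$$(f\cdot\mathrm{id},\Psi):\mathcal O^r\to\mathcal O^r\oplus F .$$
Since $F(s)$ is globally generated and $\psi$ is general, $\Psi$ is invertible. This cokernel is then $f^{-1}F$.

Thus $E$ agrees with $F(D)$ outside codimension $2$. Having homological dimension at most $1$, it is torsion-free. It is stable because $F(D)$ is. □

COROLLARY 4. — *Let $\Gamma$ be a lattice and $r\ge2$. There are finitely many stable admissible sheaves whose classes represent all the cosets of $r\Gamma$ in $r+\Gamma$.*

*Proof.* By Proposition II.6, we can choose representatives $\rho\in\Sigma\cap\Gamma$ of the finite group $\Gamma/r\Gamma$. Lemma 2 gives $F$ with $[F]\in r+\Gamma$ and gap $\max\deg\rho$. Choose $s$ with $F(s)$ globally generated. By Lemma 1 and the second example of Section III, all the classes $[F]+t^s\rho$ are realizable. □

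We can now prove the main results.

THEOREM 5. — *Let $\xi\in K(X)$ have rank $r\ge2$, and let $\Gamma$ be a lattice. There exist $\varepsilon>0$, an integer $s_0$, and nonempty bounded open intervals $U_2,\dots,U_n$, with $U_2\subset(-\infty,0)$, such that each of the following is the class of a stable reflexive sheaf which is locally free outside codimension $r+1$:*

*(a) $\ \xi+mx+\sum_{j=0}^{n-1}x^j\eta_j$, for $m$ large and $\eta_j\in\Gamma$ with $\|\eta_j\|\le\varepsilon m^{j+1}$;*

*(b) $\ \xi-t^s(mx^2+\eta)$, for $s\ge s_0$, $m\ge m_0(s)$ and $\eta\in\Gamma'$ with $\|\eta\|\le\varepsilon m$;*

*(c) $\ \xi+\sum_{j=2}^n a_jx^j$, for $m$ large and integers $a_j\in m^{j-1}U_j$.*

*In particular, if $r\ge n$, all these classes are classes of stable vector bundles.*

*Proof.* We enlarge $\Gamma$ so that it contains $\xi-r$ and $[\det\xi]-1$. Let $\tau$ and $\delta$ be as in Proposition III.3.

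(a) Choose $s$ such that $F(s)$ is globally generated for each of the sheaves $F$ of Corollary 4. For one of them, the given class equals $[F]+rt^s\beta$ with $\beta\in\Gamma$. Then
$$r\beta=mx+t^{-s}(\xi-[F])+x\cdot m(t^{-s}-1)+\sum x^jt^{-s}\eta_j=mx+\sum x^j\eta'_j .$$
For large $m$ we have $\|\eta_j'\|\le C\varepsilon m^{j+1}$, with $C$ independent of $\varepsilon$. Dividing by $r$ with bounded remainders gives
$$\beta=\lfloor m/r\rfloor x+\sum x^j\eta_j'',$$
where $\eta''_j\in\Gamma$ and $\eta_j''-\eta_j'/r$ is bounded. If $\varepsilon$ is small, then $\beta\in\Sigma$ by Proposition II.6, and Proposition 3 applies.

(b) By Lemma 2, choose $F$ with determinant $(\det\xi)(-\delta)$ and gap $\delta\deg H$. Let $s_0$ be such that $F(s_0)$ is globally generated. For $s\ge s_0$, the class
$$\zeta=\tau+t^{-s}([F]-\xi)$$
lies in $\Gamma'$. If $\varepsilon$ is small and $m$ is large compared with $\|\zeta\|$, Proposition III.3 gives a thin sheaf $S$ with $[S]^\dagger=\tau-mx^2-(\eta+\zeta)$. Its degree is $\delta\deg H$. By Lemma 1, the class
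$$[F]+t^s[S]^\dagger=\xi-t^s(mx^2+\eta)$$
is realizable.

(c) Choose $F$ with determinant $(\det\xi)(-(n+1)\delta)$ and gap $(n+1)\delta\deg H$. Fix $s\ge0$ with $F(s)$ globally generated, and put
$$\zeta=(n+1)\tau+t^{-s}([F]-\xi)\in\Gamma'.$$
Let $S_0,\dots,S_n$ be given by Proposition III.3 for classes $\eta_0,\dots,\eta_n$ still to be chosen. For any $k\ge1$, the sheaf $\bigoplus_a S_a(ak)$ is thin, of degree $(n+1)\delta\deg H$. Lemma 1 shows that
$$\xi-m\,t^sx^2\sum_{a=0}^nt^{ak}+t^s\Bigl(\zeta-Q\,x\tau-\sum_{a=0}^nt^{ak}\eta_a\Bigr) \tag{3}$$
is realizable, where $Q=\sum_{a=0}^n\sum_{0\le i<ak}t^i$.

The coefficient of $x^i$ in $Q$ is $O(k^{i+1})$. Let $P=\sum e_ix^i$ be any polynomial with integers $|e_i|\le k^{i+1}$. Apply Lemma II.3 to $P$ and $Q$. It gives $\eta_a\in\Gamma'$ with $\|\eta_a\|\le Ck$ and
$$\sum t^{ak}\eta_a=\zeta-Q\,x\tau-P\,t^{-s}x^2 .$$
These $\eta_a$ are allowed in Proposition III.3 if $k=\lfloor\theta m\rfloor$, for a small constant $0<\theta<1$. The last term of (3) is then $x^2P$.

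In the middle term of (3), the coefficient of $x^j$ is
$$(-1)^{j-1}m\sum_{a=0}^n\binom{ak+s}{j-2}=u_jm^{j-1}+O(m^{j-2})$$
for some constants $u_j$, with $u_2=-(n+1)$. We may therefore take for $U_j$ the interval with centre $u_j$ and radius $\theta^{j-1}/2$. □

THEOREM 6. — *Let $\xi\in K(X)$ have rank $r\ge2n-2$, and let $\Gamma$ be a lattice. There is $\varepsilon>0$ such that, for all large $m$, the class*
$$\xi-mx^2+\eta_0+\sum_{j=1}^{n-1}x^j\eta_j$$
*is that of a stable vector bundle whenever $\eta_0\in\Gamma'$ with $\|\eta_0\|\le\varepsilon m$, and $\eta_j\in\Gamma$ with $\|\eta_j\|\le\varepsilon m^j$ for $j\ge1$.*

*Proof.* Enlarge $\Gamma$ and take $\tau,\delta$ as before. Choose a bundle $F$ with determinant $(\det\xi)(-\delta-n+1)$ and gap $(\delta+n-1)\deg H$. Fix $s$ with $F(s)$ globally generated. Put $m'=\lfloor m/2\rfloor$ and
$$\eta=\tau+(n-1)x+t^{-s}([F]-\xi-\eta_0)\in\Gamma',$$
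$$\beta=(m-m')x+x\cdot m(t^{-s}-1)-\sum_{j\ge1}x^{j-1}t^{-s}\eta_j .$$

Take $\varepsilon$ small and $m$ large. Then $\beta\in\Sigma$ by Proposition II.6, and Proposition III.3 gives a thin sheaf $S$ with $[S]^\dagger=\tau-m'x^2-\eta$. Let $S'$ be given by Lemma III.4. The sheaf $S\oplus S'$ is $(n-2)$-thin, of degree $(\delta+n-1)\deg H$.

By Proposition IV.2(ii) and Lemma 1, the generic modification of $F$ along $S\oplus S'$ is a stable bundle. Its class is
$$[F]+t^s\bigl(\tau-m'x^2-\eta+(n-1)x-x\beta\bigr)=\xi-mx^2+\eta_0+\sum_{j\ge1}x^j\eta_j .\qquad\square$$

In the next statement, Chern classes are taken with rational coefficients, modulo numerical equivalence.

COROLLARY 7. — *Suppose that we are in one of the following two situations.*

*(i) $r\ge n$, and we prescribe the first Chern class $c_1+mH$ and the components $\mathrm{ch}_2,\dots,\mathrm{ch}_n$, where $c_1$ and the $\mathrm{ch}_j$ are fixed.*

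*(ii) $r\ge2n-2$, and we prescribe the Chern classes $c_1,\ c_2+mH^2,\ c_3,\dots,c_n$, where the $c_j$ are fixed.*

*Then, for all large $m$, there is a stable bundle of rank $r$ with these invariants if and only if there is an element of $K(X)$ of rank $r$ with these invariants.*

*Proof.* The Chern characters of elements of $K(X)$ form a finitely generated group. Choose $\Gamma$ mapping onto those of rank $0$, and such that $\Gamma'$ maps onto those which also have $c_1=0$. The second condition can be met by replacing a class $\gamma$ with $\gamma-([\det\gamma]-1)$.

Rationally, $H=x+x\gamma_0$ with $\gamma_0$ of rank $0$. In case (i), the prescribed Chern character is thus
$$mx+x\cdot m\gamma_0+\text{constant}.$$
In case (ii), let $c=1+\sum c_j$ and expand $\log(c+mH^2)=\log c+\log(1+mH^2/c)$. The prescribed Chern character takes the form
$$-mx^2+x^2\cdot m\gamma_1+\sum_{i\ge2}x^{2i-1}\cdot m^i\gamma_i+\text{constant},$$
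with fixed rational classes $\gamma_i$ of rank $0$.

Replace $m\gamma_0$ and the $m^i\gamma_i$ by elements of $\Gamma$ at bounded distance. Fix $\xi$ of rank $r$, with first Chern class $c_1$ in case (ii). If the invariants come from $K(X)$, the remaining terms differ from $\xi$ by the image of a bounded element of $\Gamma$ in case (i), and of $\Gamma'$ in case (ii). Since $m=o(m^2)$, and $m^i=o(m^{2i-1})$ for $i\ge2$, Theorems 5(a) and 6 apply. □

COROLLARY 8. — *On $\mathbf P^n_{\mathbf C}$, fix a rank $r$ and a first Chern class. There is $\varepsilon>0$ with the following properties.*

*(i) If $r\ge n$ and $N$ is large, at least $\varepsilon N^{n(n-1)/2}$ topological bundles with $c_2\le N$ have a stable algebraic structure.*

*(ii) If $r\ge2n-2$, every topological bundle with $c_2$ large and $|c_j|\le\varepsilon c_2^{\,j-1}$ for $3\le j\le n$ has a stable algebraic structure.*

*Proof.* In rank $r\ge n$, a topological bundle is determined by its class in topological $K$-theory, which is $\mathbf Z[x]$. Write this class as $\xi+\sum_{j\ge2}a_jx^j$ with $\xi=r+c_1x$. Then $a_2=-c_2+O(1)$. So (i) follows from Theorem 5(c), since $\sum_{j=2}^n(j-1)=n(n-1)/2$.

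In (ii), Newton's formulas give $a_j=\pm c_j/(j-1)!+O(c_2^{\,j-2})$. Apply Theorem 6 with $m=-a_2$, $\eta_0=\eta_1=0$, and $\eta_{j-1}=a_jx$ for $j\ge3$. □

*Remarks:*

1. Theorem 5 is optimal as regards rank and singularities. A sheaf of rank $r<n$ which is locally free outside codimension $r+2$ has $c_{r+1}=0$. But in each of the three families we can vary the coefficient of $x^{r+1}$, and hence $c_{r+1}$.

2. Stable reflexive sheaves of rank $2$ on $\mathbf P^3$ with fixed $c_1$ satisfy $c_3=O(c_2^2)$ [Ha]. So the exponent in Theorem 5(c) cannot be improved in that case.

3. Over $\mathbf C$, the bundles obtained carry irreducible Hermitian Yang–Mills connections [U&Y].

4. The constants come from convexity and boundedness arguments, and we have not made them explicit.
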